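\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}

\begin{document}
\title[Gap phenomena for squeezing functions]{Gap phenomena for squeezing functions and almost complex hyperbolic orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which numbers occur as the minimum of the squeezing function of a bounded domain with compact quotient. We prove that in every dimension $n\ge2$ these numbers are dense in an interval $[r_n,1]$ with $r_n<1$. In particular, no gap separates the unit ball from the other domains with compact quotient. As an application, we obtain compact K\"ahler--Einstein orbifolds which are not ball quotients and whose holomorphic sectional curvature is arbitrarily close to a negative constant. This is a K\"ahler analogue, for orbifolds, of the examples of Gromov and Thurston. We also show that the squeezing function of a projective $n$-fold is at least $(4n-3)^{-1/2}$, which answers a question of Deng, Guan and Zhang in the negative. Some open problems are stated at the end.
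\end{abstract}
\maketitle

\section{introduction}\label{sec:intro}

Deng, Guan and Zhang \cite{DGZ1} attached the following invariant to a bounded domain. We write $B^n$ for the unit ball of $\C^n$.

\begin{defn}
Let $D\subset\C^n$ be a bounded domain and $z\in D$. Then $s_D(z)$ is the supremum of all $r$ for which some injective holomorphic map $f:D\to B^n$ satisfies $f(z)=0$ and $rB^n\subset f(D)$. We call $s_D$ the \emph{squeezing function} and $\sigma(D)=\inf_Ds_D$ the \emph{squeezing constant} of $D$.
\end{defn}

The function $s_D$ is continuous and biholomorphically invariant, and the supremum is attained \cite{DGZ1}. So it takes the value $1$ only if $D$ is biholomorphic to the ball. On a strongly pseudoconvex domain it tends to $1$ at the boundary \cite{DGZ2}; see \cite{Qin,Zimmer} for the converse problem.

We call $D$ \emph{divisible} if a discrete group of automorphisms, possibly with torsion, acts on $D$ with compact quotient. Then $\sigma(D)$ is a positive minimum. In \cite[\S6.1]{DGZ2} it is proposed to study compact quotients and projective manifolds through squeezing functions, and the question of a \emph{gap phenomenon} is raised: which numbers can be the exact lower bound?

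The most interesting range is near $1$, where the question is whether the ball is isolated. For smoothly bounded convex domains with noncompact automorphism group it is, by Zimmer's gap theorem \cite{Zimmer} and Wong's theorem \cite{Wong}. Our main result says that for divisible domains there is no gap at $1$, nor anywhere near $1$.

\begin{thm}\label{thm:main}
For every $n\ge2$ there is $r_n<1$ such that the squeezing constants of contractible divisible domains in $\C^n$ are dense in $[r_n,1]$. In particular, for every $\eps>0$ there is a contractible divisible domain $D\subset\C^n$ with $s_D>1-\eps$ everywhere which is not biholomorphic to $B^n$.
\end{thm}

These domains are small perturbations of the Thullen domains
$$T_\alpha=\{(z,w)\in\C^{n-1}\times\C:\ |z|^2+|w|^{2\alpha}<1\},$$
the simplest Cartan--Hartogs domains.

\begin{thm}\label{thm:thullen}
For every $n\ge2$ there is $\alpha_0>1$ with the following property. For each $\alpha\in[1,\alpha_0]$ there are contractible divisible domains $D_j\subset\C^n$ and numbers $\eta_j\to0$ such that
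$$(1-\eta_j)T_\alpha\subset D_j\subset(1+\eta_j)T_\alpha,\qquad \sigma(D_j)\to\sigma(T_\alpha).$$
\end{thm}

Theorem \ref{thm:main} has a consequence in differential geometry. Gromov and Thurston \cite{GT} constructed closed manifolds with sectional curvature arbitrarily close to $-1$ which carry no hyperbolic metric. Negatively curved compact K\"ahler manifolds not covered by the ball were found by Mostow and Siu \cite{MS}, Zheng \cite{Zheng}, Deraux \cite{Deraux}, and Stover and Toledo \cite{ST}. Guenancia and Hamenst\"adt \cite{GH} found K\"ahler--Einstein examples. All of these are locally branched covers of the ball, so their cone angles are far from $2\pi$. Deraux and Seshadri \cite{DS} showed that the examples of \cite{MS,Deraux} carry no K\"ahler metric with pinching close to $1/4$. To our knowledge no almost complex hyperbolic examples were known, even among orbifolds.

\begin{thm}\label{thm:KE}
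For every $n\ge2$ and $\eps>0$ there is a compact K\"ahler--Einstein orbifold of dimension $n$ with holomorphic sectional curvature in $[-4-\eps,-4+\eps]$ whose universal covering is a bounded domain not biholomorphic to $B^n$.
\end{thm}

Our groups contain complex reflections. We do not know whether they have torsion-free subgroups of finite index, so we do not obtain Theorem \ref{thm:KE} for manifolds.

For a projective manifold $X$, the paper \cite{DGZ2} defines $s_X(x)$ as the supremum of $s_{\tilde U}(\tilde x)$. Here $U$ runs over the Zariski open neighborhoods of $x$ whose universal covering $\tilde U$ is a contractible bounded domain, and $\tilde x$ lies over $x$. Such neighborhoods exist by a theorem of Griffiths \cite{Griffiths}. It is asked in \cite{DGZ2} whether, for fixed $n>1$, every $r\in(0,1)$ equals $\inf s_X$ for some $X$ of dimension $n$. The answer is no, because here there is a gap at the lower end.

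\begin{thm}\label{thm:proj}
Every projective manifold $X$ of dimension $n$ satisfies $s_X\ge(4n-3)^{-1/2}$.
\end{thm}

The proof of Theorem \ref{thm:main} has two parts. In the first we take a cyclotomic ball quotient which has a mirror of large order $d$, and change this order to a nearby integer $d'$. The local model along the mirror becomes $T_{d'/d}$, which is close to the ball. Changing a cone angle is the idea of \cite{MS,GT}, and Thullen domains with integral exponent serve as models in \cite{MS,Zheng,GH}.

In the second part we realize the universal covering as a bounded domain. Since $d'/d$ is not an integer, the construction provides no holomorphic map to the ball. Negative curvature alone is not enough either, by the recent counterexample \cite{OpenAI}. We extend the Euler vector field of $T_{d'/d}$, with small error, to the whole covering, and then linearize it. Describing a domain through a foliation by discs through one point goes back to Lempert \cite{Lempert}; see also \cite{BD}.

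In \S\ref{sec:thullen} we put a metric on $T_\alpha$, and in \S\ref{sec:orbifold} we construct the orbifolds. The vector field is built in \S\ref{sec:field} and linearized in \S\ref{sec:embedding}. The four theorems are deduced in \S\ref{sec:applications}, and \S\ref{sec:further} lists some problems.

\section{Geometry of Thullen domains}\label{sec:thullen}

Fix $n\ge2$. We give $B^n$ the K\"ahler metric with potential $-\log(1-|\zeta|^2)$. It is Euclidean at $0$ and has holomorphic sectional curvature $-4$. The unit disc $\Delta$ gets the metric $|d\tau|/(1-|\tau|^2)$. We identify a $(1,0)$-vector with the real vector having the same components. The Euler field $\sum\zeta_k\partial/\partial\zeta_k$ is denoted by $E$, and geodesic balls by $B(x,\rho)$.

\begin{defn}
An \emph{$\eps$-pinched manifold} is a complete simply connected K\"ahler manifold of dimension $n$ with holomorphic sectional curvature in $[-4-\eps,-4+\eps]$.
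\end{defn}

By polarization, the curvature tensor of such a manifold differs from that of $B^n$ by $O(\eps)$. We always take $\eps$ so small that the sectional curvature lies in $[-5,-1/2]$.

Let $\alpha\ge1$. On $T_\alpha$ put $\kappa=|w|^2(1-|z|^2)^{-1/\alpha}\in[0,1)$. Fix a smooth function $\chi_0$ with values in $[0,1]$, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,1]$. Set
$$f_\alpha(\kappa)=\chi_0(\kappa)\kappa+(1-\chi_0(\kappa))\kappa^\alpha,\qquad
2\psi=-\log(1-|z|^2)-\log(1-f_\alpha(\kappa)).$$
Let $g_\alpha$ be the complex Hessian of $2\psi$. On $\{\kappa\ge1/2\}$ it is the pull-back of the metric of $B^n$ under the locally defined map $(z,w)\mapsto(z,w^\alpha)$.

For $\gamma\in\operatorname{Aut}(B^{n-1})$ we have $1-|\gamma z|^2=|J(z)|^2(1-|z|^2)$, where $J$ is holomorphic and has no zeros. The maps
\begin{equation}\label{eq:aut}
(z,w)\mapsto(\gamma z,\ e^{i\theta}J(z)^{1/\alpha}w)
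\end{equation}
preserve $\kappa$ and change $\psi$ by the pluriharmonic function $-\log|J|$. So they preserve $g_\alpha$. They act transitively on $\{w=0\}$.

\begin{prop}\label{prop:model}
For $\alpha$ near $1$, $g_\alpha$ is a complete K\"ahler metric. Let $r$ be the distance from $0$. As $\alpha\to1$, the following hold uniformly on $T_\alpha$:
\begin{enumerate}
\item the holomorphic sectional curvature is $-4+o(1)$;
\item $|\nabla\psi|\le1+o(1)$ and $\langle\nabla\psi,\nabla r\rangle\ge\tanh r-o(1)$;
\item $E=e^{2\psi}(\nabla\psi+o(1))$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E'=\sum z_k\partial_{z_k}+\alpha^{-1}w\partial_w$. For $\alpha=1$ we have $\psi=\log\cosh r$, the curvature is $-4$, and
\begin{equation}\label{eq:exact}
|\nabla\psi|\le1,\qquad \operatorname{Hess}\psi+d\psi\otimes d\psi\ge g_\alpha,\qquad e^{-2\psi}E'=\nabla\psi .
\end{equation}
For general $\alpha$ the same holds on $\{\kappa\ge1/2\}$, since $E'$ is the Euler field in the coordinates $(z,w^\alpha)$.

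Consider a point $(a,w')$ with $\kappa\le1/2$. We pull back by \eqref{eq:aut}, where $\gamma$ is the involution exchanging $0$ and $a$ and $J=\sqrt{1-|a|^2}/(1-\langle z,a\rangle)$. The point becomes $(0,w)$ with $|w|^2\le1/2$. The function $\psi$ becomes
$$\psi+\log|1-\langle z,a\rangle|-\tfrac12\log(1-|a|^2).$$
The field $E'$ becomes $V+\alpha^{-1}(1-V\log J)w\partial_w$, where $V=\gamma^*\sum z_k\partial_{z_k}$ satisfies $(1-|a|^2)|V(0)|\le1$. Near the compact set of these points $(0,w)$, the potential converges in $C^\infty$ as $\alpha\to1$, and the derivatives of $\log|1-\langle z,a\rangle|$ are bounded independently of $a$. Hence $g_\alpha$ is positive, (1) holds, and \eqref{eq:exact} holds up to a uniform error $\eta=o(1)$.

The metric is complete because $\psi$ is proper and Lipschitz. Along a unit speed geodesic from $0$ we have $\psi''\ge1-\eta-(\psi')^2$ and $\psi'(0)=0$. This gives (2). Finally, $w\partial_w$ is invariant under \eqref{eq:aut}, so $|w\partial_w|\le C/(1-f_\alpha(\kappa))\le Ce^{2\psi}$. As $E-E'=(1-\alpha^{-1})w\partial_w$, we get (3).
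\end{proof}

\section{Construction of the orbifolds}\label{sec:orbifold}

\begin{prop}\label{prop:orbifold}
Let $\eps>0$ be small, and let $d'\ge d\ge7$ and $q\ge5$ be integers. If $\alpha=d'/d$ is close enough to $1$, in terms of $n$ and $\eps$ only, then there are an $\eps$-pinched manifold $X$ and a nonempty closed set $Z\subset X$ such that:
\begin{enumerate}
\item a group of holomorphic isometries acts properly discontinuously on $X$ with compact quotient;
\item for $o\in Z$ and $\rho\le\frac14\log(q/2)$, the ball $B(o,\rho)$ is holomorphically isometric to $B(0,\rho)\subset(T_\alpha,g_\alpha)$;
\item the holomorphic sectional curvature equals $-4$ at all points at distance at least $2$ from $Z$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1. A lattice with a reflection of order $d$.} Let $\omega=e^{2\pi i/d}$. The real subfield of $\mathbb Q(\omega)$ has degree at least $2$. Choose an algebraic integer $a>0$ in it which is negative under all its other embeddings, and consider the Hermitian form
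$$\langle x,x\rangle=-a|x_0|^2+|x_1|^2+\dots+|x_n|^2 .$$
It has signature $(n,1)$, and it is positive definite at the other archimedean places. By the theorem of Borel and Harish-Chandra \cite{BHC}, its unitary group over $\mathbb Z[\omega]$ is a cocompact lattice in $U(n,1)$. This lattice contains $\iota=\operatorname{diag}(1,\dots,1,\omega)$. Let $\Gamma(q)$ be the principal congruence subgroup of level $q$, and let $\Gamma$ be the image of $\Gamma(q)\langle\iota\rangle$ in $\operatorname{Aut}(B^n)$. We use the coordinates $(z,u)=(x_1,\dots,x_n)/(\sqrt a\,x_0)$ on $B^n$. Then $\iota(z,u)=(z,\omega u)$, and its mirror $H=\{u=0\}$ corresponds to the orthogonal complement of $e_n$.

Let $x=\gamma e_n$ with $\gamma\in\Gamma(q)$, and write $x_n=1+qb$ with $b\in\mathbb Z[\omega]$. At a definite place $x$ is a unit vector. So $b=0$ forces $x=e_n$. If $b\ne0$, then $b$ has absolute value at most $2/q<1$ at every definite place. Its norm is a nonzero integer, so $|b|\ge1$. In that case
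$$\cosh d(H,\gamma H)=|\langle x,e_n\rangle|\ge q-1 .$$
We have $\tanh^2d((z,u),H)=|u|^2/(1-|z|^2)$. It follows that the tube
$$W=\{|u|^2<(1-2/q)(1-|z|^2)\}$$
is disjoint from $\gamma W$ for every $\gamma\in\Gamma$ outside the stabilizer $\Gamma_H$ of $H$. Thus $W/\Gamma_H$ is an open subset of the compact space $B^n/\Gamma$.

\emph{Step 2. Changing the order.} Let $W'=\{\kappa^\alpha<1-2/q\}\subset T_\alpha$. The relation $u^d=w^{d'}$ identifies $W/\langle\iota\rangle$ with the quotient of $W'$ by the rotations of $w$ of order dividing $d'$.

The elements of $\Gamma_H$ have the form $(z,u)\mapsto(\gamma z,J(z)u)$. Let $\Lambda$ consist of all their lifts, that is, of the maps $(z,w)\mapsto(\gamma z,J'(z)w)$ with $J'^{\,d'}=J^d$. These maps are of the form \eqref{eq:aut}. They act properly discontinuously on $W'$, and $W'/\Lambda=W/\Gamma_H$ because $\iota\in\Gamma_H$.

The sets $W\setminus\{u=0\}$ and $W'\setminus\{w=0\}$ are unramified coverings of the same space. So the two orbifold structures on $W/\Gamma_H$ agree off the image of $H$. We replace $W/\Gamma_H$ by $W'/\Lambda$ and give this piece the metric $g_\alpha$. Since $1-2/q>1/2$, this agrees with the old metric near the boundary of the tube. The result is a compact K\"ahler orbifold. By Proposition \ref{prop:model}, its holomorphic sectional curvature lies in $[-4-\eps,-4+\eps]$.

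\emph{Step 3. The universal covering.} A complete Riemannian orbifold of nonpositive curvature is developable (Gromov; see \cite[Chapter III.$\mathcal G$, Corollary 2.16]{BH}). So the universal covering $X$ of our orbifold is a manifold. It is $\eps$-pinched and satisfies (1). Let $Z\subset X$ be the preimage of the image of $\{w=0\}$.

The set $W'$ is simply connected. So for each $o\in Z$ the map $W'\to W'/\Lambda$ lifts to a holomorphic local isometry $W'\to X$ sending a point of $\{w=0\}$ to $o$. After composing with \eqref{eq:aut}, this point is $0$. The function $\psi$ is $2$-Lipschitz, vanishes at $0$, and is at least $\frac12\log(q/2)$ outside $W'$. Hence $B(0,\rho)\subset W'$. A local isometry commutes with the exponential maps, and these are diffeomorphisms here. This proves (2). Statement (3) holds because every point with $\kappa\le1/2$ is at distance less than $2$ from $\{w=0\}$.
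\end{proof}

\section{Extension of the Euler field}\label{sec:field}

In this section and the next, $X$ is an $\eps$-pinched manifold with a base point $o$. We put $r=d(o,\cdot)$ and $X_t=\{r<t\}$. We assume that $X_{2t_0}$ is identified with the ball $B(0,2t_0)$ of $(T_\alpha,g_\alpha)$, where $1\le\alpha\le1+\eps$. So $E$ is defined on $X_{2t_0}$.

Constants $C$ depend only on $n$. The symbol $o(1)$ denotes a quantity which tends to $0$ as $\eps\to0$. Its rate may depend on constants declared to be fixed, but on nothing else.

\subsection{Local coordinates}

Put $\varrho_y=\sqrt{1+d(y,\cdot)^2}$. By the Hessian comparison theorem, $|\nabla\varrho_y|\le1$, the complex Hessian of $\varrho_y$ lies between $C^{-1}$ and $C$ times the metric, and $\log r$ is plurisubharmonic. In particular $X$ and all its geodesic balls are Stein.

\begin{lem}\label{lem:chart}
There are a constant $C_0=C_0(n)$ and a function $R=R(\eps)$, tending to $\infty$ as $\eps\to0$, with the following property. For each $x\in X$ there is an injective holomorphic map $\Phi_x:B(x,10R)\to B^n$ with $\Phi_x(x)=0$ whose image contains $B(0,9R)$. It changes distances by at most $1/R$, and lengths of vectors by at most a factor $C_0$.
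\end{lem}

\begin{proof}
It suffices to construct such a map on $B(x,\rho)$ for fixed $\rho$, with error $o(1)$ in the distances. Let $I:T_xX\to T_0B^n$ be a complex linear isometry, and let $\Psi=\exp_0\circ I\circ\exp_x^{-1}$. Compare the Jacobi equations in parallel frames. They show that on $B(x,\rho+3)$ the differential of $\Psi$ is within $o(1)$ of a complex linear isometry. So there $\Psi$ changes distances by $o(1)$, and $|\dbar\Psi|=o(1)$.

H\"ormander's estimate, with a large multiple of $\varrho_x$ as weight, gives a solution of $\dbar u=\dbar\Psi$ on $B(x,\rho+3)$ with $\|u\|_{L^2}=o(1)$. Since $X$ is K\"ahler, the Laplacian of $u$ is the divergence of a field of size $o(1)$. In the coordinates $\Psi$ this is a uniformly elliptic equation in divergence form. The local maximum estimate \cite[Theorem 8.17]{GiT} gives $|u|=o(1)$ on $B(x,\rho+2)$. Put $\Phi_x=\Psi-u$.

For $y\in B(0,\rho+1)$, the map $\Phi_x|B(x,\rho+2)$ has degree one at $y$. The fiber over $y$ is a compact analytic set, hence finite. Local degrees are positive, so the fiber is one point. Thus $\Phi_x$ has a holomorphic inverse on $B(0,\rho+1)$. The Ahlfors--Schwarz lemma bounds the differential of this inverse. To bound $d\Phi_x$ at $p$, move $\Phi_x(p)$ to $0$ by an automorphism of $B^n$ and apply the Cheng--Yau gradient estimate \cite{CY} to the components on $B(p,1)$.
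\end{proof}

We let $R$ grow so slowly that the inclusion of $B(0,10R)\subset T_\alpha$ into $B^n$ is also defined and changes distances by at most $1/R$. We assume $t_0\ge2R$.

Let $S=\{h>0\}$, where $h=\operatorname{Re}w-|z|^2$, be the Siegel model of $B^n$. Put $\ee=(0,1)$, and let $K_\rho\subset S$ be the closed geodesic ball of radius $\rho$ about $\ee$. The function $-\frac12\log h$ is a Busemann function. Its gradient lines are the real lines parallel to $\ee$, and $|\partial_w|=1/(2h)$.

For $r(x)\ge R$, let $x^-$ be the point of the segment $[x,o]$ at distance $R/2$ from $x$. We compose $\Phi_x$ with a biholomorphism $B^n\to S$ to obtain a chart $\varphi_x$ with $\varphi_x(x)=\ee$ and $\varphi_x(x^-)=\lambda\ee$ for some $\lambda>1$.

\begin{lem}\label{lem:transition}
Fix $\rho$. Let $r(x),r(y)\ge R$ and $d(x,y)\le\rho$, and put $s=r(y)-r(x)$.
\begin{enumerate}
\item On $B(x,\rho)$ we have $r=r(x)-\frac12\log h\circ\varphi_x+o(1)$.
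\item On $K_\rho$, the map $\varphi_y\circ\varphi_x^{-1}$ is $o(1)$-close in $C^1$ to an affine automorphism $\gamma$ of $S$ with $\gamma_*\partial_w=e^{2s}\partial_w$.
\item If $x$ and $y$ lie on one ray from $o$, we may take $\gamma(z,w)=(e^sUz,e^{2s}w)$ with $U$ unitary.
\end{enumerate}
\end{lem}

\begin{proof}
For $p\in B(x,\rho)$, the segment $[p,o]$ passes within $\rho$ of $x^-$, by convexity of the distance. So the gradients of $r$ and $d(x^-,\cdot)$ at $p$ make an angle $O(\rho/R)$. Hence
$$r(p)-r(x)=d(x^-,p)-d(x^-,x)+o(1).$$
Since $\lambda\to\infty$, this gives (1).

By Montel's theorem and (1), any limit of the transition maps as $\eps\to0$ is a holomorphic isometry $\gamma$ of $S$ with $h\circ\gamma=e^{2s}h$. Such a map is a composition of a Heisenberg translation with a map $(e^sUz,e^{2s}w)$. This gives (2). In case (3) we have $d(x,y)=|s|$. By (1) this forces $\varphi_x(y)=e^{-2s}\ee+o(1)$, so the translation is trivial.
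\end{proof}

For a holomorphic vector field $Y$, write $Y^x=(\varphi_x)_*Y$. We regard it as a $\C^n$-valued function and measure it in the Euclidean norm. Put $\mu_Y=|Y|$ on $\{r\ge1\}$ and $\mu_Y=1$ on $X_1$.

\begin{defn}
The field $Y$ is \emph{$(\rho,\delta)$-vertical at $x$} if $|Y^x-a\ee|\le\delta|a|$ on $K_\rho$ for some $a\in\C\setminus\{0\}$. It is \emph{tame} on a set if $\mu_Y(p)\le e^m\mu_Y(q)$ for all $p,q$ in that set with $d(p,q)\le1$.
\end{defn}

The constant $m=m(n)$ is fixed as follows. By Proposition \ref{prop:model}, $\mu_E$ is comparable to $e^{2\psi}$, and $\psi$ is $2$-Lipschitz. We choose $m$ so large that $Y$ is tame on any set where $|Y-E|\le\mu_E/2$. We also require that $Y$ is tame on $B(x,2)$ whenever it is $(3,1/2)$-vertical at $x$.

\begin{lem}\label{lem:start}
For fixed $\rho$, the field $E$ is $(\rho,o(1))$-vertical at all $x$ with $R\le r(x)\le t_0$.
\end{lem}

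\begin{proof}
By Proposition \ref{prop:model}, $E=e^{2\psi}(\nabla r+o(1))$ on balls of fixed radius about $x$. So the fields $e^{-2\psi(x)}E^x$ form a normal family, and any limit $V$ as $\eps\to0$ has no zeros. Along a real trajectory of $E$ near $x$, the increase of $r$ is at least $1-o(1)$ times the length. Hence along a real trajectory of $V$, the increase of $-\frac12\log h$ is at least the distance between the endpoints. These trajectories are therefore gradient lines. So $V$ is a real multiple of $\partial_w$ at every point. Being holomorphic, it is a constant multiple.
\end{proof}

\subsection{The \texorpdfstring{$\dbar$}{d-bar}-equation}

The change of weight in the next proof is taken from Berndtsson and Charpentier \cite{BC}.

\begin{lem}\label{lem:dbar}
There is an integer $N=N(n)\ge1$ with the following property. Let $\beta$ be a smooth bounded $\dbar$-closed $(0,1)$-form on $X_t$ with values in $TX$, vanishing on $X_1$. Then $\dbar u=\beta$ has a solution which vanishes to second order at $o$ and satisfies
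$$|u(p)|\le C\sup_q|\beta(q)|\,e^{N(r(p)-r(q))-m\,d(p,q)},\qquad p\in X_{t-1}.$$
\end{lem}

\begin{proof}
The manifold $X_t\setminus\{o\}$ carries a complete K\"ahler metric. So the following estimate holds on it \cite{Demailly}. If a weight makes the Nakano curvature of $TX\otimes K_X^{-1}$ at least $A>0$, then the minimal solution of $\dbar v=\beta'$ satisfies $\|v\|^2\le A^{-1}\|\beta'\|^2$.

Choose $m'>m$ such that $\int_Xe^{-2(m'-m)d(p,\cdot)}\le C$. Put
$$\phi=2N\varrho_o+(n+1)\log\frac{r^2}{1+r^2},\qquad\theta=2m'\varrho_p .$$
For both weights $\phi$ and $\phi-\theta$ we can take $A=N/C-C$. Let $u$ be the minimal solution in $L^2(e^{-\phi})$. It does not depend on $p$. It is holomorphic near $o$, and the singularity of $\phi$ makes it vanish there to second order.

Since $\theta$ is bounded on $X_t$, the field $ue^{-\theta}$ is orthogonal to the holomorphic fields in $L^2(e^{-\phi+\theta})$. Therefore
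$$\int|u|^2e^{-\phi-\theta}\le A^{-1}\int|\beta-u\,\dbar\theta|^2e^{-\phi-\theta}.$$
For large $N$ the term containing $\dbar\theta$ can be absorbed, and we get
$$\int|u|^2e^{-\phi-\theta}\le\int|\beta|^2e^{-\phi-\theta}.$$
We conclude with the local estimate $|u(p)|\le C(\|u\|_{L^2(B(p,1))}+\sup_{B(p,1)}|\beta|)$. This follows from the Bochner--Martinelli formula in the chart $\Phi_p$.
\end{proof}

\subsection{One step of the extension}

Let $t\ge2R$, let $Y$ be holomorphic on $X_{t+1}$, and let $r(x)=t$. Define a local field $S_xY$ by
$$(S_xY)^x(\xi)=\sum_{j=1}^N(-1)^{j-1}\binom Nj\,Y^x(\xi+j\ee).$$
Since $h(\xi+j\ee)>1$, this field is defined on every ball of fixed radius about $x$ when $\eps$ is small. Thus it extends far beyond $X_{t+1}$. The coefficients add up to $1$, and $Y-S_xY$ is a finite difference of order $N$.

\begin{lem}\label{lem:step}
There is $s_1=s_1(n)$ with the following property. Fix $\ell\ge1$. Let $\eps$ be small, let $t\ge2R$, and let $Y$ be holomorphic and tame on $X_{t+1}$. Then there is a holomorphic field $Y'$ on $X_{t+\ell}$ such that $Y'-Y$ vanishes to second order at $o$, and
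\begin{align}
|Y'-S_xY|&\le o(1)\mu_Y(x)&&\text{on }B(x,\ell),\text{ whenever }r(x)=t,\label{eq:step1}\\
|Y'-Y|&\le Ce^{r-t}\mu_Y&&\text{on }X_{t-s_1}.\label{eq:step2}
\end{align}
\end{lem}

\begin{proof}
Choose $s_1\ge4$ with $Ne^{-2s_1}\le1$, and fix $b>\ell+s_1$.

Let $r(x)=r(x')=t$, with $d(x,x')$ at most a fixed constant. The affine map in Lemma \ref{lem:transition}(2) then commutes with translation by $\ee$. By tameness and Cauchy's estimates,
\begin{equation}\label{eq:compatible}
|S_xY-S_{x'}Y|\le o(1)\mu_Y(x)
\end{equation}
on every ball of fixed radius about $x$.

Next let $r(p)=t-s$ with $s_1\le s\le b+1$, and let $x$ be the point with $r(x)=t$ on the ray through $p$. In the chart $\varphi_p$, the field $Y-S_xY$ is an $N$-th difference of $Y^p$ with step $e^{-2s}\ee$, up to an error $o(1)\mu_Y(p)$. Since $|Y^p|\le C\mu_Y(p)$ on $K_2$, we get
\begin{equation}\label{eq:difference}
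|Y-S_xY|(p)\le(Ce^{-2Ns}+o(1))\,\mu_Y(p).
\end{equation}

Take a partition of unity $\chi_i$ near the shell $\{t-b-1\le r\le t+\ell+1\}$. We choose it so that $\chi_i$ is supported in a ball of radius $2$ about a point $p_i$ of the shell, and $\sum|d\chi_i|\le C$. Let $x_i$ be the point with $r(x_i)=t$ on the ray through $p_i$. Let $\chi$ be a cut-off function which is $0$ for $r\le t-b-1$ and $1$ for $r\ge t-b$. Put
$$\tilde Y=(1-\chi)Y+\chi\sum_i\chi_i\,S_{x_i}Y\qquad\text{on }X_{t+\ell+1}.$$

Let $\hat p$ denote the point of $\overline{X_t}$ nearest to $p$. The map $p\mapsto\hat p$ is $1$-Lipschitz, so $\mu_Y(\hat q)\le e^{m(d(p,q)+1)}\mu_Y(\hat p)$. The form $\dbar\tilde Y$ is supported in the shell. By \eqref{eq:compatible} and \eqref{eq:difference},
$$|\dbar\tilde Y(q)|\le(Ce^{-2Nb}+o(1))\,\mu_Y(\hat q).$$
Lemma \ref{lem:dbar} gives $u$ with $\dbar u=\dbar\tilde Y$ and
$$|u(p)|\le(Ce^{-Nb}+o(1))\,e^{N(r(p)-t)}\mu_Y(\hat p)\qquad\text{on }X_{t+\ell}.$$

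Let $Y'=\tilde Y-u$. For small $\eps$, the last estimate together with \eqref{eq:compatible} and \eqref{eq:difference} gives \eqref{eq:step2}, with $C$ independent of $b$. It also gives \eqref{eq:step1} with the factor $Ce^{(N+m)\ell-Nb}+o(1)$. Since $b$ was arbitrary, we may let it tend to $\infty$ slowly as $\eps\to0$.
\end{proof}

The next lemma is the reason why the errors do not accumulate.

\begin{lem}\label{lem:contract}
Fix $s_0>0$ and put $C_1=2^Ne^{s_0}$. There are $\rho\ge3$ and $L\ge1$, depending only on $n$ and $s_0$, with the following property. Suppose $Y$ is $(\rho,\delta)$-vertical at $x$, where $C_1\delta\le1/2$. Let $y$ lie on the ray through $x$, and put $s=r(y)-r(x)$. Then $S_xY$ is
\begin{enumerate}
\item $(3,C_1\delta+o(1))$-vertical at $y$ if $-s_0\le s\le L$;
\item $(\rho,\delta/2+o(1))$-vertical at $y$ if $s=L$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $A_s(z,w)=(e^{-s}z,e^{-2s}w)$. Let $Q$ be the Euclidean closure of $\bigcup_{s\ge-s_0}A_s(K_4)$. It is a compact subset of $\overline S$ containing $0$. Choose $\rho$ so that the interior of $K_\rho$ contains $Q+j\ee$ for $1\le j\le N$. Then $G=(S_xY)^x-a\ee$ is holomorphic on a fixed Euclidean neighborhood of $Q$, and $|G|\le2^N\delta|a|$ there.

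Write $G=(G',G_n)$. In the chart $A_s^{-1}\circ\varphi_x$, the field $S_xY$ equals
$$e^{2s}\big(a\ee+(e^{-s}G',G_n)\circ A_s\big).$$
By Lemma \ref{lem:transition}(3), this chart differs from $\varphi_y$ by a unitary map of $z$ and an error $o(1)$. This gives (1). For large $L$, Cauchy's estimate near $0$ gives
$$|(e^{-L}G',G_n)\circ A_L-G_n(0)\ee|\le\delta|a|/4\qquad\text{on }K_{\rho+1}.$$
Since $|a+G_n(0)|\ge|a|/2$, we get (2).
\end{proof}

\subsection{The global vector field}

\begin{prop}\label{prop:field}
Let $0<\delta\le1/2$. If $\eps$ is small enough in terms of $n$ and $\delta$, then there is a tame holomorphic vector field $Y$ on $X$ such that:
\begin{enumerate}
\item $Y$ is $(3,\delta)$-vertical at every $x$ with $r(x)\ge R$;
\item $Y-E$ vanishes to second order at $o$, and $|Y-E|\le Ce^{r-t_0}\mu_E$ on $X_{t_0-s_1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $s_0\ge s_1+4$ be large in terms of $n$ and $\delta$, as specified below. Take $C_1,\rho,L$ from Lemma \ref{lem:contract}. Put
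$$\delta'=\delta/(4C_1),\qquad \ell=L+\rho+s_0+4,\qquad t_k=t_0+kL .$$
Starting from $Y_0=E$, we construct holomorphic fields $Y_k$ on $X_{t_k+\rho+1}$ with the following properties.
\begin{itemize}
\item[(a)] $Y_k$ is $(\rho,\delta')$-vertical where $r=t_k$.
\item[(b)] $Y_k$ is $(3,\delta/2)$-vertical where $t_{k-1}-s_0\le r\le t_k$. For $k=0$ the range is $R\le r\le t_0$.
\item[(c)] $Y_k$ is $(3,\delta)$-vertical where $R\le r\le t_k$, and it is tame on $X_{t_k+1}$.
\end{itemize}
For $k=0$ these hold by Lemma \ref{lem:start} and the choice of $m$.

Given $Y_{k-1}$, let $Y_k$ be the field provided by Lemma \ref{lem:step} with $t=t_{k-1}$. Then (a) and (b) follow from Lemma \ref{lem:contract} and \eqref{eq:step1}. The smallness of $\eps$ needed for this does not depend on $k$.

To prove (c), we iterate \eqref{eq:step2}. For $i\le k$ this gives
\begin{equation}\label{eq:sum}
|Y_k-Y_i|\le\Big(\prod_{l\ge i}(1+Ce^{r-t_l})-1\Big)\mu_{Y_i}\le Ce^{r-t_i}\mu_{Y_i}\quad\text{on }X_{t_i-s_1}.
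\end{equation}
Let $R\le r(x)\le t_k$. If $r(x)>t_{k-1}-s_0$, then (b) applies to $Y_k$ at $x$. Otherwise let $i$ be the least index with $r(x)\le t_i-s_0$. By (b), $|Y_i^x-a\ee|\le\delta|a|/2$ on $K_3$ for some $a\ne0$. By \eqref{eq:sum}, $|Y_k^x-Y_i^x|\le Ce^{-s_0}|a|$ on $K_3$. This constant $C$ depends only on $n$, so we may choose $s_0$ with $Ce^{-s_0}\le\delta/2$. Then $Y_k$ is $(3,\delta)$-vertical at $x$.

On $X_{R+1}$ we have $|Y_k-E|\le\mu_E/2$, by \eqref{eq:sum} and $t_0\ge2R$. By the choice of $m$, the field $Y_k$ is tame on $X_{t_k+1}$. This proves (c).

By \eqref{eq:sum}, the fields $Y_k$ converge locally uniformly on $X$. The estimates above pass to the limit $Y$.
\end{proof}

\section{Global embeddings}\label{sec:embedding}

In this section we prove the following.

\begin{thm}\label{thm:embedding}
There is $\eps_0=\eps_0(n)>0$ with the following property. Let $\alpha_j\to\alpha$ in $[1,1+\eps_0]$, and let $\rho_j\to\infty$. Let $X_j$ be $\eps_0$-pinched manifolds in which a ball $B(o_j,\rho_j)$ is identified with $B(0,\rho_j)\subset(T_{\alpha_j},g_{\alpha_j})$. Then for large $j$ there are injective holomorphic maps $F_j:X_j\to\C^n$ which converge to the identity locally uniformly on $T_\alpha$ and satisfy
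$$(1-\eta_j)T_\alpha\subset F_j(X_j)\subset(1+\eta_j)T_\alpha,\qquad\eta_j\to0 .$$
\end{thm}

We keep the setting of \S\ref{sec:field}, and let $Y$ be as in Proposition \ref{prop:field}. We first linearize $Y$ on a large ball, by Poincar\'e's method.

On a given compact convex neighborhood of $0$ in $T_\alpha$ we have $|Y-E|\le\eta|\zeta|^2$ in the Euclidean norm, where $\eta\to0$ as $t_0\to\infty$. Along a solution of $\zeta'=-Y(\zeta)$ this gives
$$|(e^s\zeta(s))'|\le\eta e^{-s}|e^s\zeta(s)|^2 .$$
So $F_0(\zeta(0))=\lim_{s\to\infty}e^s\zeta(s)$ defines a holomorphic map with $dF_0(Y)=F_0$ and $dF_0(o)=\mathrm{id}$. As $t_0\to\infty$, it is defined on every ball of fixed radius about $o$, and converges there to the identity.

We take $t_0$ so large, in terms of $\eps$, that $F_0$ embeds $X_{10R}$ into $B^n$, changes distances by at most $2/R$, and covers $B(0,9R)$. In this chart $Y$ is the Euler field.

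By tameness, $o$ is the only zero of $Y$. Hence $Y$ defines a nonsingular holomorphic foliation of the blow-up of $X$ at $o$, transverse to the exceptional divisor. Each leaf is immersed in $X$. By the Ahlfors--Schwarz lemma, its universal covering is $\Delta$, and the resulting map $\nu:\Delta\to X$ is $(1+o(1))$-Lipschitz.

Write $\nu^*Y=y(\tau)\partial_\tau$. The form $d\tau/y$ has no zeros. Its poles are the points of $\nu^{-1}(o)$, and they are simple with residue $1$. So
$$P=\exp\int\frac{d\tau}{y}$$
is a holomorphic function on $\Delta$, defined up to a constant factor. Its derivative has no zeros, and $P^{-1}(0)=\nu^{-1}(o)$. Let $\mathcal S_P$ be its Schwarzian derivative.

\begin{lem}\label{lem:leaves}
If $\delta$ and $\eps$ are small enough, then:
\begin{enumerate}
\item every leaf passes through $o$;
\item $(1-|\tau|^2)^2|\mathcal S_P(\tau)|\le1/10$ on $\Delta$;
\item $|P''(0)/P'(0)|\le1/10$ if $\nu(0)=o$.
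\end{enumerate}
\end{lem}

\begin{proof}
Take any sequence of data with $\delta,\eps\to0$, and any covering maps $\nu$ of leaves. We suppress the index, pass to subsequences freely, and put $x=\nu(0)$. We construct holomorphic maps $\pi$ into the leaf, defined on discs which exhaust $\Delta$, with $\pi(0)=\nu(0)$ and
\begin{equation}\label{eq:plaque}
d(\pi(0),\pi(\tau))\to d_\Delta(0,\tau).
\end{equation}

\emph{Case 1: $r(x)\le R$.} In the chart $F_0$ the leaf runs along a line $\C v$, where $|v|=1$. In particular it passes through $o$. Put $\pi(\tau)=F_0^{-1}(M(\tau)v)$, where $M\in\operatorname{Aut}(\Delta)$ and $M(0)v=F_0(x)$. Then \eqref{eq:plaque} holds. Along $\pi$, the function $P$ is a constant multiple of $M$.

\emph{Case 2: $r(x)>R$.} Let $a$ be the constant in the definition of verticality at $x$. By tameness the fields $Y^x/a$ are locally bounded on $S$. They converge to $\ee$ on $K_3$, hence on all of $S$.

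We claim that $a\to\infty$. Fix $\rho_0$ with $e^{2\rho_0}>2C_0^2$. The convergence just proved holds for every choice of points $p$ with $r(p)\ge R$ in place of $x$. Recall that $|\partial_w|=1/(2h)$. So eventually, for all such $p$, moving from $p$ a distance $\rho_0$ towards $o$ decreases $|Y|$. Hence $|Y(x)|$ is at least the minimum of $|Y|$ on $\{R-\rho_0\le r\le R\}$. This minimum tends to $\infty$ by Propositions \ref{prop:model} and \ref{prop:field}(2), which proves the claim.

Put $w=(1+\tau)/(1-\tau)$. Let $\pi(\tau)$ be the image of $x$ under the flow of $Y/a$ at the complex time $w-1$. Then $\varphi_x\circ\pi\to(0,w)$ locally uniformly, so \eqref{eq:plaque} holds. Moreover the leaf contains a point with $r<r(x)-1$. Along $\pi$, the function $P$ is a constant multiple of $e^{w/a}$. The Schwarzian derivative of this function at $\tau=0$ is $-2/a^2$, which tends to $0$.

To prove (1), choose $x$ on the leaf with $r(x)$ within $1$ of its infimum. Then Case 2 cannot occur, so the leaf passes through $o$.

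For (2) and (3), lift $\pi$ to a map $k$ with $\pi=\nu\circ k$ and $k(0)=0$. Since $\nu$ is $(1+o(1))$-Lipschitz, \eqref{eq:plaque} shows that any limit of the maps $k$ satisfies $|k(\tau)|\ge|\tau|$. So the limit is a rotation. In both cases $\mathcal S_{P\circ k}(0)\to0$, and therefore $\mathcal S_P(0)\to0$. This gives (2), because the quantity in (2) is invariant under $\operatorname{Aut}(\Delta)$. If $x=o$, then $P\circ k$ is linear, so $P''(0)/P'(0)\to0$. This gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embedding}]
Fix $\delta$, and then $\eps=\eps_0$, so small that Proposition \ref{prop:field} and Lemma \ref{lem:leaves} apply. Let $X=X_j$ and $t_0=\rho_j/2$, with $j$ large.

By Nehari's theorem \cite{Nehari}, a locally injective holomorphic function on $\Delta$ with $(1-|\tau|^2)^2|\mathcal S_P|\le2$ is injective. So every $P$ is injective, and $\nu^{-1}(o)$ is a single point. Hence each leaf is a disc which meets the exceptional divisor exactly once. Normalize so that $\nu(0)=o$ and $P'(0)=1$, and define
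$$F(\nu(\tau))=P(\tau)\,\nu'(0)\in T_oX=\C^n .$$
The map $F$ is injective on each leaf and sends different leaves into different lines. So it is injective on $X$.

Along the leaves $F$ satisfies $dF(Y)=F$, and therefore it agrees with $F_0$ where the latter is defined. Any point other than $o$ can be moved into the domain of $F_0$ by finitely many local flow maps of $Y$. Near that point, $F$ is a constant multiple of $F_0$ composed with these maps. Thus $F$ is holomorphic.

It remains to locate the image. The function $T=P''/P'$ satisfies $T'=T^2/2+\mathcal S_P$. Suppose $|T|\le\frac15(1-|\tau|)^{-1}$ on an initial part of a radius. Then on that part Lemma \ref{lem:leaves} gives
$$|T(\tau)|\le\frac1{10}+\Big(\frac1{50}+\frac1{10}\Big)\Big(\frac1{1-|\tau|}-1\Big)<\frac1{5(1-|\tau|)} .$$
So this bound holds on all of $\Delta$, and $|P'(\tau)|\le(1-|\tau|)^{-1/5}$. Since $\nu$ is $2$-Lipschitz, we get for $0<c<1$
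$$|F(\nu(\tau))-F(\nu(c\tau))|\le C(1-c)^{4/5},\qquad r(\nu(c\tau))\le2\operatorname{artanh}c .$$

Write $F_j$ for the map $F$ of $X_j$. On the ball of radius $2\operatorname{artanh}c$, the maps $F_j$ converge to the identity, and the limit of the images lies in $T_\alpha$. Letting $c\to1$, we see that $F_j(X_j)$ eventually lies in any given neighborhood of $\overline{T_\alpha}$. By Rouch\'e's theorem it eventually contains any given compact subset of $T_\alpha$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Squeezing constants of divisible domains}

We need a variant of the stability theorems in \cite[\S2]{DGZ2}.

\begin{lem}\label{lem:stable}
Suppose $(1-\eta_j)T_\alpha\subset D_j\subset(1+\eta_j)T_\alpha$ with $\eta_j\to0$, and let $p_j\to p\in T_\alpha$. Then $s_{D_j}(p_j)\to s_{T_\alpha}(p)$.
\end{lem}

\begin{proof}
Let $D'\subset D$ be bounded domains and $0<c<1$. Suppose $D'$ contains the Kobayashi ball of $D$ with center $z$ and radius $\operatorname{artanh}c$. If $f$ is extremal for $s_D(z)$, then $f^{-1}(c\,s_D(z)B^n)$ lies in this ball. Hence $s_{D'}(z)\ge c\,s_D(z)$.

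Kobayashi balls in the convex domain $T_\alpha$ are relatively compact. So for large $j$ this observation applies to both inclusions in the statement, and
$$s_{(1-\eta_j)T_\alpha}(p_j)\ge c\,s_{D_j}(p_j)\ge c^2s_{(1+\eta_j)T_\alpha}(p_j).$$
Now use the continuity of $s_{T_\alpha}$ and let $c\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thullen}]
Choose $\alpha_0\in(1,1+\eps_0]$ so that, for $\alpha\le\alpha_0$, the metric $g_\alpha$ is $\eps_0$-pinched and Proposition \ref{prop:orbifold} applies with $\eps=\eps_0$. Given $\alpha\in[1,\alpha_0]$, take rational numbers $\alpha_j=d_j'/d_j\to\alpha$ in $[1,\alpha_0]$ with $d_j\ge7$, and integers $q_j\to\infty$. Let $(X_j,Z_j)$ be given by Proposition \ref{prop:orbifold}.

Apply Theorem \ref{thm:embedding} with $o_j\in Z_j$. The domains $D_j=F_j(X_j)$ are bounded, contractible and divisible, and they satisfy the required inclusions. Lemma \ref{lem:stable} gives $\limsup\sigma(D_j)\le\sigma(T_\alpha)$.

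For the opposite inequality, regard $s_{D_j}$ as a function $s_j$ on $X_j$. It does not depend on the embedding. Let $x_j\in X_j$ be arbitrary points. After passing to a subsequence, there are two cases.

Suppose $d(x_j,Z_j)$ is bounded. We apply Theorem \ref{thm:embedding} with $o_j$ a point of $Z_j$ nearest to $x_j$. The points $F_j(x_j)$ stay in a compact subset of $T_\alpha$. So Lemma \ref{lem:stable} gives $\liminf s_j(x_j)\ge\sigma(T_\alpha)$.

Suppose $d(x_j,Z_j)\to\infty$. Then balls about $x_j$ with radii tending to $\infty$ have constant holomorphic sectional curvature $-4$. By Cartan's theorem they are holomorphically isometric to balls in $T_1=B^n$. We apply Theorem \ref{thm:embedding} with $o_j=x_j$ and with all exponents equal to $1$. Lemma \ref{lem:stable} gives $s_j(x_j)\to1$.

Hence $\sigma(D_j)\to\sigma(T_\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
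The proof that $\sigma(D_j)\to\sigma(T_\alpha)$ did not use the group action. It applies equally to $X_j=T_{\alpha_j}$ and $Z_j=\{w=0\}$, for any real numbers $\alpha_j\to\alpha$ in $[1,\alpha_0]$. So $\alpha\mapsto\sigma(T_\alpha)$ is continuous on $[1,\alpha_0]$.

We have $\sigma(T_1)=1$. The circular domain $T_{\alpha_0}$ is not a linear image of $B^n$, so by Cartan's linearity theorem it is not biholomorphic to $B^n$. Therefore $r_n:=\sigma(T_{\alpha_0})<1$. Every number in $[r_n,1]$ equals $\sigma(T_\alpha)$ for some $\alpha\in[1,\alpha_0]$, and Theorem \ref{thm:thullen} applies.
\end{proof}

\subsection{Almost complex hyperbolic K\"ahler--Einstein orbifolds}

\begin{proof}[Proof of Theorem \ref{thm:KE}]
Take divisible domains $D_j$ as constructed above, with $\sigma(D_j)<1$ and $\sigma(D_j)\to1$. They are Stein. So each has a unique complete K\"ahler--Einstein metric $g_j$ with the Einstein constant of $B^n$ \cite{MY}. This metric is invariant, and it descends to the compact orbifold quotient. It remains to show that the holomorphic sectional curvature of $g_j$ at arbitrary points $p_j$ tends to $-4$. The argument is standard.

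Using extremal maps, we may assume that $p_j=0$ and $c_jB^n\subset D_j\subset B^n$ with $c_j\to1$. The function $u_j=\frac1{n+1}\log\det g_j$ is a potential of $g_j$, and it solves
$$\det(\partial_k\partial_{\bar l}u_j)=e^{(n+1)u_j}.$$
By Yau's Schwarz lemma for volume forms \cite{Yau}, $u_j$ lies between the corresponding potentials of $B^n$ and $c_jB^n$. So $u_j\to-\log(1-|\zeta|^2)$ locally uniformly.

Yau's Schwarz lemma for metrics, applied to the inclusion $D_j\to B^n$, bounds $g_j$ from below. The bound on the determinant then bounds $g_j$ from above on compact subsets of $B^n$. By the Evans--Krylov and Schauder estimates, $u_j$ converges in $C^\infty$ near $0$. Hence the curvature tensor of $g_j$ at $0$ converges to that of the ball.
\end{proof}

\subsection{Squeezing functions of projective manifolds}

This subsection is independent of the preceding ones. We follow the construction of Griffiths \cite{Griffiths}, and add punctures so as to make the fibration almost trivial on a large part of the universal covering. Write $\Delta_c=c\Delta$.

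\begin{prop}\label{prop:griffiths}
Let $X$ be a smooth quasi-projective variety of dimension $n\ge1$. Let $x\in X$, let $V$ be a neighborhood of $x$ in the usual topology, and let $0<c<1$. Then there are a Zariski open neighborhood $U$ of $x$, a contractible domain $\Omega$, and a holomorphic covering $\pi:\Omega\to U$ with $\pi(0)=x$, such that
$$\Delta_c^n\subset\Omega\subset\Delta\times\Delta_2^{n-1},\qquad\pi(\Delta_c^n)\subset V .$$
\end{prop}

\begin{proof}
We use induction on $n$. By Artin's theorem on elementary fibrations \cite{Artin}, we may shrink $X$ so that $X=\mathcal C\setminus\mathcal D$. Here $f:\mathcal C\to B$ is a smooth projective family of connected curves over a smooth variety $B$, and $\mathcal D\to B$ is finite and \'etale. Let $b=f(x)$. After shrinking $B$, there is a morphism $g:\mathcal C\to\mathbb P^1$ which is nonconstant on every fiber.

Choose a dense sequence of distinct points $a_i\in\mathbb P^1$ which avoids $g(x)$, the set $g(\mathcal D_b)$, and the critical values of $g|\mathcal C_b$. For $k\ge3$ let
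$$p_k:\Delta\to X_b\setminus g^{-1}\{a_1,\dots,a_k\}$$
be a universal covering with $p_k(0)=x$. These maps form a normal family. By Hurwitz's theorem and the density of the $a_i$, every limit is constant. Fix $k$ with $p_k(\overline{\Delta_c})\subset V$. For $n=1$ this finishes the proof.

Let $n\ge2$. We add $g^{-1}\{a_1,\dots,a_k\}$ to $\mathcal D$, and shrink $B$ so that $\mathcal D\to B$ is again finite and \'etale. Let $\mathcal T$ be the Teichm\"uller space of the Fuchsian group of $p_k$.

We recall the Bers fiber space \cite{Bers}. A point $\tau\in\mathcal T$ determines a quasidisc $Q_\tau$. It is the image of $\Delta$ under a quasiconformal map of $\C$ which is conformal outside $\overline\Delta$ and equals $\zeta+O(1/\zeta)$ near $\infty$. By Koebe's theorem $Q_\tau\subset\Delta_2$, and at the base point $Q_\tau=\Delta$. The set $\{(\tau,\zeta):\zeta\in Q_\tau\}$ is open in $\mathcal T\times\C$, and it covers the universal family over $\mathcal T$ holomorphically.

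On a simply connected neighborhood $V'$ of $b$, our family is induced by a holomorphic map $\tau_0:V'\to\mathcal T$ sending $b$ to the base point. We take $V'$ so small that $\Delta_c\subset Q_{\tau_0(b')}$ for all $b'\in V'$, and that the covering map sends $V'\times\Delta_c$ into $V$.

Apply the induction hypothesis to $(B,b,V',c)$. It gives a covering $\pi':\Omega'\to U'$. The family pulled back to $\Omega'$ is induced by a holomorphic map $\tau:\Omega'\to\mathcal T$ which equals $\tau_0\circ\pi'$ on $\Delta_c^{n-1}$. Put
$$\Omega=\{(z,\zeta):z\in\Omega',\ \zeta\in Q_{\tau(z)}\}.$$
This is a topological disc bundle over $\Omega'$, hence contractible. It covers $U=X\cap f^{-1}(U')$ and satisfies the required inclusions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
The domain $\Omega$ of Proposition \ref{prop:griffiths} satisfies $cB^n\subset\Omega\subset\sqrt{4n-3}\,B^n$. So $s_X(x)\ge c/\sqrt{4n-3}$ for every $c<1$.
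\end{proof}

\section{Further study}\label{sec:further}

\subsection{Removing the torsion}
Do the groups of Proposition \ref{prop:orbifold} have torsion-free subgroups of finite index, for some ratios $d'/d>1$ arbitrarily close to $1$ and arbitrarily large $q$? A positive answer would give Theorem \ref{thm:KE} for compact manifolds. The branched covers of Stover and Toledo \cite{ST} correspond to the case where $d$ divides $d'$, and so they do not reach this range.

\subsection{Other values of the squeezing constant}
Our number $r_n$ is not explicit. The orbifolds of \S\ref{sec:orbifold} can be defined, as complex orbifolds, for every positive rational $\alpha$. Does Theorem \ref{thm:thullen} hold for all $\alpha>0$? Are the squeezing constants of divisible domains in $\C^n$ dense in $[0,1]$?

\subsection{Projective manifolds}
Theorem \ref{thm:proj} is sharp for $n=1$. For $n\ge2$ we know neither the best constant nor the value of the squeezing function of $\mathbb P^n$.

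\end{document}
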